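\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}

\title{Quadratic normality of smooth surfaces of large degree\\
in the projective fourspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\II{\mathcal I}
\def\OO{\mathcal O}
\def\H{\mathrm H}
\def\h{\mathrm h}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\section{Introduction}
In this paper we prove that {\it every smooth complex surface of
sufficiently large degree in~$\P^4$ is quadratically normal}
(Theorem~\ref{th:main}). Equivalently, the smooth surfaces
$X\subset\P^4$ with $\H^1\II_X(2)\neq0$ form finitely many families.

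Recall that $X$ is called $t$-normal if $\H^1\II_X(t)=0$, that is, if every
section of~$\OO_X(t)$ is the restriction of a form of degree~$t$.
Severi~\cite{severi} showed in 1901 that the projected Veronese surface is
the only smooth surface in~$\P^4$ which is not $1$-normal. For $t=2$ there
are more exceptions. They include the irregular elliptic surfaces of
degree~$12$ found by Abo and Ranestad~\cite{ar}, and the surfaces of
degree~$16$ obtained by pulling back the Veronese surface by a general
quadratic map. Our theorem does for these exceptions what the theorem of
Ellingsrud and Peskine~\cite{ep} does for surfaces of non-general type.

Earlier extensions of Severi's theorem concern varieties of higher
dimension. Zak~\cite{zak} treated linear normality. Smooth subvarieties of
codimension two in~$\P^n$ were shown to be $2$-normal for $n\geq10$
in~\cite{pls} and~\cite{ein}, and $t$-normal for $n\geq3t^2+2t+2$
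in~\cite{ran}. For threefolds in~$\P^5$, Peskine and Van de Ven conjectured
that only the Palatini scroll fails to be $2$-normal (see~\cite{dms}).
We know of no earlier bound in the case of surfaces.

The first part of the proof applies to every~$t$. A section~$z$
of~$\OO_X(t)$ satisfies an algebraic equation of low degree, so it extends
to a possibly multivalued function near~$X$. We show that, for $X$ of large
degree, the formal neighbourhood of~$X$ has too few sections to carry even
a two-valued function of this kind. It follows that {\it $z$ is the
restriction of a quotient $p/q$ of forms with $\deg q<t$}
(Theorem~\ref{th:rational}). Counting sections on a formal neighbourhood is
an idea of Hartshorne~\cite{hartshorne}, and degree bounds of this sort for
curves on surfaces are due to Nori~\cite{nori} (see also~\cite{bc}). The
new point is that the count can be made with a constant smaller than~$2$
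(Theorem~\ref{th:volume}). This rests on the self-intersection formula and
the Miyaoka--Yau inequality. Surfaces on hypersurfaces of bounded degree
need a separate argument, which uses liaison.

For $t=2$ there remains the possibility that $q$ is linear. Then a special
hyperplane section of~$X$ lies on a cubic surface, exactly as happens for
the surfaces of~\cite{ar}. The second part of the proof excludes this in
large degree. We do not obtain an explicit bound for the degree, and we do
not prove $t$-normality for $t\geq3$.

\section{Preliminaries}
We collect here the numerical facts about surfaces in~$\P^4$, and the
properties of volumes, which are used later.

\subsection{Notation and basic inequalities}
Throughout, $S=\C[x_0,\dots,x_4]$, $X$ is a smooth connected surface
in~$\P^4$, and
\begin{itemize}
\item[-] $H$ and $K$ are its hyperplane class and canonical class;
\item[-] $d=H^2$ is its degree and $\pi$ its sectional genus;
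\item[-] $N$ is its normal bundle and $L=c_1(N)=K+5H$;
\item[-] $\sigma=d^2/(H\cdot L)=d^2/(2\pi-2+4d)$.
\end{itemize}
We write $a_+=\max(a,0)$. Since only large degrees matter, by~\cite{ep} we
may and do {\it assume that $X$ is of general type and $d\geq100$}.

The bundle~$N$ is globally generated, and $c_2(N)=d^2$ by the
self-intersection formula. Hence $c_2(X)=K\cdot L+10d-d^2$, and the
Miyaoka--Yau inequality $K^2\leq3c_2(X)$ (see~\cite{miyaoka}) reads
$3d^2\leq2L^2-5H\cdot L+5d$. As $H\cdot L>d$, this and the Hodge index
theorem give
\begin{equation}
  L^2\geq\tfrac32\,d^2,\qquad H\cdot L\geq\sqrt{3/2}\;d^{3/2}.
\label{eq:bmy}
\end{equation}
In particular $\pi\geq H\cdot L/3$ and $\sigma\leq\sqrt d$. Also
$\sigma\geq1/2$, because $2\pi-2\leq d(d-3)$.

Let $\P(N)$ be the bundle of rank one quotients of~$N$ and $\xi$ its
tautological class, which is nef. Since $N^\vee\simeq N(-L)$, the sections
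of $\Sym^mN^\vee(n)$ are those of $nH+m(\xi-L)$ on~$\P(N)$. We have
\begin{equation}
  \xi^3=L^2-d^2\geq\tfrac12\,d^2,\qquad
  \bigl(nH+m(\xi-L)\bigr)\cdot\xi^2=nH\cdot L-md^2.
\label{eq:xi}
\end{equation}
The next lemma is a variant of an inequality of~\cite{ep}; compare
also~\cite[Lemma~1.1]{efg}.

\begin{lem}
If $\Sym^mN^\vee(n)$ has a non-zero section, then $n\geq m\sigma$.
In particular, $X$ lies on no hypersurface of degree less than~$\sigma$.
\label{th:sigma}
\end{lem}
\begin{proof}
The first claim follows from~(\ref{eq:xi}), as $\xi$ is nef. An equation
of~$X$ of minimal degree~$s$ has a partial derivative which does not vanish
on~$X$, so it gives a non-zero section of~$N^\vee(s)$.
\end{proof}

\begin{lem}
For $j\geq1$ we have $\h^0\OO_X(j)\leq32\,\sigma j^3$.
\label{th:castelnuovo}
\end{lem}
\begin{proof}
This is Castelnuovo's argument (cf.~\cite[Chapter~III]{acgh}). Let $C$ be a
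smooth hyperplane section of~$X$ and $\Gamma$ a general hyperplane section
of~$C$. For $i\geq1$, the set~$\Gamma$ imposes
$a+1=\h^0\OO_C(i)-\h^0\OO_C(i-1)$ conditions on $|\OO_C(i)|$, where
$1\leq a\leq d-1$. By uniform position, any $a+1$ of its points impose
independent conditions. Put $n=\lceil(d-1)/a\rceil\leq2d/a$. Taking
products of sections, we see that $\Gamma$ imposes independent conditions
on $|\OO_C(l)|$ for all $l\geq ni$. So $\H^1\OO_C(l-1)\to\H^1\OO_C(l)$ is
injective for these~$l$, and $\H^1\OO_C(ni)=0$. By Riemann--Roch,
$\pi\leq nid\leq2id^2/a$. Thus $a+1\leq6i\sigma+1\leq8i\sigma$. Summing
twice, we get $\h^0\OO_X(j)\leq(j+1)^2\cdot8j\sigma$.
\end{proof}

\subsection{Volumes}
The volume of a divisor~$D$ on a smooth projective variety of
dimension~$r$ is $\vol(D)=\limsup r!\,\h^0(nD)/n^r$. It extends to a
continuous homogeneous function on real numerical
classes~\cite[\S2.2]{laz}. For fixed divisors $D_1,\dots,D_k$ and integers
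$m_1,\dots,m_k$ one has
\begin{equation}
  \h^0\Bigl(\sum m_iD_i\Bigr)\leq
  \frac1{r!}\vol\Bigl(\sum m_iD_i\Bigr)+o(|m|^r).
\label{eq:uniform}
\end{equation}
This follows from continuity, by comparing $\sum m_iD_i$ with the multiples
of a nearby rational class to which a small ample class has been added.
If $A$ is nef and big, then
\begin{equation}
  \vol(D)\leq\frac{(D\cdot A^{r-1})_+^{\,r}}{(A^r)^{r-1}}
\label{eq:kt}
\end{equation}
by the Khovanskii--Teissier inequality and Fujita
approximation~\cite[\S1.6, \S11.4]{laz}.

\section{A volume estimate}
We measure the size of the formal neighbourhood of~$X$ by
\[
  v(X)=\limsup_{n\to\infty}\frac{24}{n^4}
       \sum_{m\geq0}\h^0\bigl(\Sym^mN^\vee(n)\bigr).
\]
By Lemma~\ref{th:sigma}, only the terms with $m\leq n/\sigma$ contribute.
Filtering the forms of degree~$n$ by their order along~$X$ shows that
$v(X)\geq1$.

\begin{thm}
$v(X)\leq1.99$.
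\label{th:volume}
\end{thm}
\begin{proof}
Write $H\cdot L=\lambda d^{3/2}$, so that $\lambda>1.22$
by~(\ref{eq:bmy}). We distinguish two cases.

\medskip\noindent
{\it Case 1: $N$ is slope semistable with respect to~$H$.}
For $u\geq0$ put
\[
  w(u)=d^{-1/2}\vol\bigl(H+ud^{-1/2}(\xi-L)\bigr).
\]
By~(\ref{eq:uniform}) we have $v(X)\leq4\int_0^\infty w(u)\,du$.
From~(\ref{eq:kt}) with $A=\xi$, and~(\ref{eq:xi}), we get
\begin{equation}
  w(u)\leq4(\lambda-u)_+^3.
\label{eq:tail}
\end{equation}
For a second bound, fix a smooth curve $C\in|eH|$ on which $N$ is
semistable; it exists by~\cite{mr}. The symmetric powers of $N^\vee|_C$ are
semistable, and a semistable bundle of rank~$r$ and slope~$\mu$ on a curve
has at most $r(\mu+1)_+$ independent sections. Restricting the twists by
$-iC$, $i\geq0$, to~$C$, we find
\[
  \h^0\bigl(\Sym^mN^\vee(n)\bigr)\leq
  (m+1)\left(\frac{(nd-mH\cdot L/2)_+^2}{2d}+O(n)\right),
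\]
with a constant depending on $X$ and~$e$. Hence
\begin{equation}
  w(u)\leq3u(1-\lambda u/2)_+^2.
\label{eq:head}
\end{equation}
If $\lambda\geq1.42$, then~(\ref{eq:head}) gives
$v(X)\leq4/\lambda^2<1.99$. Otherwise we choose $a\leq1$ and
use~(\ref{eq:head}) for $u\leq a$ and~(\ref{eq:tail}) for $u\geq a$:
\[
  v(X)\leq\Phi_a(\lambda)
  :=6a^2-4\lambda a^3+\tfrac34\lambda^2a^4+4(\lambda-a)^4.
\]
The function~$\Phi_a$ is convex, so on an interval it is bounded by its
values at the two ends. The following values, rounded upwards, finish this
case:
\[
\begin{array}{c|c|c|c}
 [\lambda_1,\lambda_2] & a & \Phi_a(\lambda_1) & \Phi_a(\lambda_2)\\ \hline
 {[1.22,\,1.33]} & 0.8 & 1.924 & 1.976\\
 {[1.33,\,1.39]} & 0.9 & 1.989 & 1.989\\
 {[1.39,\,1.42]} & 1   & 1.982 & 1.957
\end{array}
\]

\medskip\noindent
{\it Case 2: $N$ is not semistable.}
On a suitable blow-up of~$X$, the pull-back of~$N$ is an extension of line
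bundles
\[
  0\to\OO(M)\to N\to\OO(Q)\to0
\]
with $Q\cdot H=\kappa d^{3/2}$ and $\kappa<\lambda/2$. Here $Q$ is nef,
$M+Q=L$ and $M\cdot Q=d^2$. We first show that
\begin{equation}
  \tau:=\kappa(\lambda-\kappa)\geq2/5.
\label{eq:tau}
\end{equation}
If $\kappa\lambda\geq1$, then $\tau\geq1/2$. Suppose $\kappa\lambda<1$.
The intersection form is negative definite on~$H^\perp$, so
\[
  (Q\cdot L-\kappa\lambda d^2)^2\leq(\kappa^2d^2-Q^2)(\lambda^2d^2-L^2).
\]
Now $Q^2\geq0$ and $Q\cdot L=d^2+Q^2\geq d^2$. With~(\ref{eq:bmy}) we
obtain $(1-\kappa\lambda)^2\leq\kappa^2(\lambda^2-3/2)$, that is,
$\tau\geq1/2-\kappa^2/4$. Since $\kappa^2\leq\tau$, this
proves~(\ref{eq:tau}).

The bundle $\Sym^mN^\vee$ is filtered by the line bundles $\OO(-iM-jQ)$
with $i+j=m$. So by~(\ref{eq:uniform}),
\[
  v(X)\leq12\iint_{x,y\geq0}\frac{\vol(D)}{d}\,dx\,dy,
  \qquad D=H-d^{-1/2}(xM+yQ).
\]
Put $\alpha=1-(\lambda-\kappa)x-\kappa y$ and $\beta=1-x/\kappa$. For
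$c\geq0$ the class $A=H+cQ/(\kappa\sqrt d)$ is nef, and it satisfies
$D\cdot A\leq d(\alpha+c\beta)$ and $A^2\geq d(1+2c)$. Thus
\[
  \frac{\vol(D)}d\leq\frac{(\alpha+c\beta)_+^2}{1+2c}.
\]
It follows that $\vol(D)/d$ vanishes if $\alpha<0$ or $\beta<0$, and that
it is always at most~$\alpha^2$. If $\alpha\geq\beta>0$, the choice
$c=(\alpha-\beta)/\beta$ shows that it is at most $\beta(2\alpha-\beta)$.
The substitution $(x,y)\mapsto(\alpha,\beta)$ preserves area. For
$x,y\geq0$ we have $\beta\leq1$ and, by~(\ref{eq:tau}),
\[
  \alpha\leq1-\tau(1-\beta)\leq\alpha_1:=\beta+\tfrac35(1-\beta).
\]
Integrating over $0\leq\alpha\leq\beta$ and over
$\beta\leq\alpha\leq\alpha_1$, we get
\[
  v(X)\leq12\int_0^1\Bigl(\frac{\beta^3}3
       +\beta\alpha_1(\alpha_1-\beta)\Bigr)d\beta
  =1+\frac35+\frac9{25}=1.96. \qedhere
\]
\end{proof}

\section{An extension theorem}
In this section $t\geq1$ is fixed. We show that sections of~$\OO_X(t)$
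extend to~$\P^4$ with poles of small degree.

\begin{thm}
There is a number $d_0(t)$ with the following property. If
$X\subset\P^4$ is a smooth surface of degree at least $d_0(t)$ and
$z\in\H^0\OO_X(t)$, then there are forms $p$ and~$q$ such that
$\deg q<t$, $q|_X\neq0$ and $qz=p$ on~$X$.
\label{th:rational}
\end{thm}

The theorem is the combination of the two propositions below, which treat
large and bounded~$\sigma$ respectively. For both we use the following
notation. Let $R=S[Z]$ with $\deg Z=t$, and let $J\subset R$ be the kernel
of the map to $\bigoplus_j\H^0\OO_X(j)$ which sends $Z$ to~$z$. It is a
prime ideal. We regard $Z$ as the fibre coordinate on the total space~$W$
of~$\OO_{\P^4}(t)$, and embed $X$ in~$W$ as the graph of~$z$.

\begin{prop}
There is a number $\sigma_0(t)$ such that the conclusion of
Theorem~\ref{th:rational} holds whenever $\sigma\geq\sigma_0(t)$.
\label{th:large}
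\end{prop}
\begin{proof}
Let $G$ be a non-zero homogeneous element of~$J$ of minimal degree~$k$. It
is irreducible. Since $\dim R_j\geq j^5/(120t)$,
Lemma~\ref{th:castelnuovo} gives $k\leq63\sqrt{t\sigma}$ for $\sigma\geq1$.
So we can choose $\sigma_0(t)$ such that
\begin{equation}
  2k<\sigma\qquad\text{and}\qquad1.99\,(1-2k/\sigma)^{-4}<2.
\label{eq:choice}
\end{equation}
By Lemma~\ref{th:sigma}, $G$ involves~$Z$. By minimality,
$\partial G/\partial Z$ restricts to a non-zero section~$\gamma$
of~$\OO_X(k-t)$. Hence the integral hypersurface $V'=\{G=0\}\subset W$ is
\'etale over~$\P^4$ at the generic point of~$X$.

We filter $(R/G)_n$ by the order of vanishing along~$X$ on~$V'$. Taking
leading forms embeds the $m$-th graded piece in the space of rational
sections of $\Sym^mN^\vee(n)$. We claim that these leading forms become
regular after multiplication by~$\gamma^{2m}$.

To see this, take analytic coordinates $(y,w)=(y_1,y_2,w_1,w_2)$ on~$\P^4$
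near any point of~$X$, with $X=\{w=0\}$. Trivialize~$\OO(1)$ and put
$\zeta=Z-z(y)$. Then $G=\gamma(y)\zeta+g$ with $g\in(w_1,w_2,\zeta^2)$.
After the substitution $w=\gamma^2w'$, $\zeta=\gamma\zeta'$ we have
\[
  G/\gamma^2=\zeta'+g',\qquad g'\in(w_1',w_2',\zeta'^2),
\]
where $g'$ is a power series whose coefficients are holomorphic in~$y$.
Solving for~$\zeta'$, we find that along~$X$ every element of $(R/G)_n$ is
a power series in~$w'$ with coefficients holomorphic in~$y$. This proves
the claim.

So the $m$-th graded piece embeds in $\H^0(\Sym^mN^\vee(n+2mk))$. If it is
not zero, then $m\sigma\leq n+2mk$ by Lemma~\ref{th:sigma}, and hence
$n+2mk\leq n':=\lfloor n/(1-2k/\sigma)\rfloor$. Therefore
\[
  \dim(R/G)_n\leq\sum_{m\geq0}\h^0\bigl(\Sym^mN^\vee(n')\bigr).
\]
The left side is $(k/t)\,n^4/24+O(n^3)$. Letting $n\to\infty$, we deduce
from Theorem~\ref{th:volume} and~(\ref{eq:choice}) that $k<2t$. Thus
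$G=qZ-p$, with $\deg q=k-t<t$ and $q|_X=\gamma\neq0$.
\end{proof}

\begin{prop}
Fix $\sigma_1$. If $\sigma\leq\sigma_1$ and $d$ is sufficiently large in
terms of $t$ and~$\sigma_1$, then $X$ is $t$-normal.
\label{th:bounded}
\end{prop}
\begin{proof}
In this proof all bounds and implied constants depend only on $t$
and~$\sigma_1$. By Lemma~\ref{th:castelnuovo}, $X$ lies on an irreducible
hypersurface $V=\{F=0\}$ of bounded degree~$s$. By Lemma~\ref{th:sigma} we
have $s\geq\sigma$, that is,
\begin{equation}
  2\pi-2\geq d^2/s-4d.
\label{eq:genus}
\end{equation}
We shall show that $V$ is normal and that $z$ extends to~$V$.

Since $\dim(R/F)_j$ grows like~$j^4$, Lemma~\ref{th:castelnuovo} also gives
an element $G\in J$ of bounded degree which is not a multiple of~$F$. Let
$\overline W$ be the $\P^1$-bundle which compactifies~$W$, and let
$V_1\subset\overline W$ be the closure of a component of $\{F=G=0\}$
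containing~$X$. It is a threefold. As $d$ is large, $X$ lies in no surface
of bounded degree. So $V_1$ maps onto~$V$, say with degree~$\delta$, and
both $V$ and~$V_1$ are smooth at the generic point of~$X$.

Take a general hyperplane of~$\P^4$, and let $C$ be the corresponding
section of~$X$. Let $T$ be a resolution of the preimage of the hyperplane
in~$V_1$, on which the partial derivatives of~$F$ generate the ideal of a
divisor~$A$. Let $B$ be the pull-back to~$T$ of $\overline W\setminus W$.
We identify $C$ with its strict transform on~$T$. The polynomials $F$
and~$G$ have bounded degree, so by noetherian induction the resolutions can
be chosen in such a way that $(T,H,A,B)$ varies in a bounded family.

The class~$H$ is nef and big on~$T$, with $H^2=\delta s$. Hence $cH-K_T$ is
effective for some bounded~$c$, and for degree reasons it does not
contain~$C$. So $K_T\cdot C\leq cd$. Adjunction, (\ref{eq:genus}) and the
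Hodge index theorem give
\[
  d^2/s-O(d)\leq C^2\leq d^2/(\delta s).
\]
Thus $\delta=1$, and the class $C-(d/s)H\in H^\perp$ has
self-intersection~$O(d)$. By the Hodge index theorem again,
\begin{equation}
  A\cdot C=\frac ds\,A\cdot H+O(\sqrt d),\qquad
  B\cdot C=\frac ds\,B\cdot H+O(\sqrt d).
\label{eq:AB}
\end{equation}
Since $B\cdot C=0$, we get $B\cdot H=0$. To treat~$A$, we link $X$ to a
surface of comparatively small degree.

\begin{lem}
There is a form~$F'$ of degree $k=d/s+O(d^{2/3})$ which vanishes on~$X$ but
not on~$V$.
\end{lem}
\begin{proof}
A general plane section~$\Gamma$ of~$C$ lies on an irreducible plane curve
of degree~$s$. By B\'ezout's theorem its Hilbert function satisfies
$h_\Gamma(i)\geq si-s^2$ for $i<d/s$, and it increases strictly until it
reaches~$d$. So for $j\geq0$,
\[
  \h^1\OO_C(j)\leq\sum_{i>j}\bigl(d-h_\Gamma(i)\bigr)
  \leq\frac{(d-sj)_+^2}{2s}+O(d).
\]
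By Riemann--Roch and~(\ref{eq:genus}),
\[
  \h^0\OO_C(j)\leq\frac{sj^2}2-\frac{(sj-d)_+^2}{2s}+O(d).
\]
Summing over $0\leq j\leq k$, where $d/s\leq k\leq2d/s$, we obtain
\[
  \h^0\OO_X(k)\leq\frac{sk^3}6-\frac{(sk-d)^3}{6s^2}+O(d^2).
\]
On the other hand $\dim(S/F)_k=sk^3/6+O(d^2)$. This is larger as soon as
$sk-d$ exceeds a suitable multiple of~$d^{2/3}$.
\end{proof}

Since $sk<2d$, the surface~$X$ has multiplicity one in $\{F=F'=0\}$. So the
maps $dF:N\to\OO_X(s)$ and $dF':N\to\OO_X(k)$ are generically independent.
Blow up points of~$X$ until the image of~$dF$ becomes a line
bundle~$\OO(Q)$, and let $\OO(M)$ be the kernel. Then $Q$ is nef and
$Q\cdot H=sd-A\cdot C$. Moreover $kH-M$ is effective, because $dF'$ is
non-zero on~$\OO(M)$. Therefore
\[
  d^2=c_2(N)=M\cdot Q\leq k\,(sd-A\cdot C),
\]
and $A\cdot C\leq d(sk-d)/k=O(d^{2/3})$. By~(\ref{eq:AB}) we conclude that
$A\cdot H=0$.

This means that the hypersurface~$V$ is smooth in codimension one, and
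hence normal. As $\delta=1$, the threefold~$V_1$ is the closure of the
graph of a rational section of~$\OO_V(t)$. As $B\cdot H=0$, this section
has no polar divisor. So it is regular, and is the restriction of a
form~$p$. Finally $z=p|_X$, because $X\subset V_1$.
\end{proof}

\section{Hyperplane sections on cubic surfaces}
We first explain what is left to do for $t=2$. Suppose that $qz=p$ with $q$
linear, and that $z$ is not the restriction of a quadric. Then $q$ does not
divide~$p$, and the hyperplane section $X\cap\{q=0\}$ lies on the cubic
surface $\{q=p=0\}$. For a general hyperplane, Roth's lifting
theorem~\cite{roth} would put $X$ on a cubic hypersurface. But our
hyperplane is special, and both the curve and the cubic may be singular,
reducible or non-reduced. We start with two lemmas which control these
degenerations.

\begin{lem}
Suppose that $X$ is not contained in a hyperplane. Let $Y$ be an effective
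divisor of degree~$b$ on~$X$ which is a subscheme of a plane. Then
$b(b-4)\leq H\cdot L$, and
$\h^0\OO_Y(Y+(j-1)H)\leq\binom{j+2}2$ for $j\geq0$.
\label{th:plane}
\end{lem}
\begin{proof}
The scheme~$Y$ is a plane curve, so $b(b-3)=Y^2+K\cdot Y$. As $H-Y$ is
effective, we have $Y^2\leq b^2/d\leq b$ and
$K\cdot Y\leq L\cdot Y\leq L\cdot H$. This gives the first claim.

Let $\Gamma$ be a component of~$Y$. If the divisor $2\Gamma$ were contained
in the plane, then $\Gamma$ would have the same normal bundle in~$X$ as in
the plane. Then $\Gamma^2=(\deg\Gamma)^2$, contrary to the Hodge index
theorem. So a general hyperplane through the plane cuts out $Y+Y'$, where
$Y'$ has no component in common with~$Y$. Hence $\OO_Y(Y+(j-1)H)$ is a
subsheaf of~$\OO_Y(j)$.
\end{proof}

\begin{lem}
Let $C$ be a hyperplane section of~$X$ which lies on an irreducible cubic
surface~$T$. Let $\ell$ be a line whose multiplicity in~$C$ is greater than
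the multiplicity~$m$ of~$T$ along~$\ell$. Then $T$ is smooth at every point
of~$\ell$, and $C\cdot\ell\geq-3$ on~$T$.
\label{th:line}
\end{lem}
\begin{proof}
Let the hyperplane be $\{x_0=0\}$ and let $\ell=\{x_0=x_1=x_2=0\}$. On~$X$
the form~$x_0$ vanishes at least doubly along~$\ell$. So $x_1$ and~$x_2$
induce sections $a_1,a_2$ of $\OO_\ell(H-\ell)$ without common zero. They
are forms in $x_3,x_4$ of degree $1-\ell^2$, which is at least~$2$ because
$X$ is of general type. Let $f_m$ be the part of degree~$m$ in $x_1,x_2$ of
the equation $f(x_1,\dots,x_4)$ of~$T$. Since $f|_X$ vanishes to order
greater than~$m$ along~$\ell$, we have $f_m(a_1,a_2,x_3,x_4)=0$. So
$a_2x_1-a_1x_2$ divides the cubic form~$f_m$, and must be proportional to
it. Hence $m=1$ and $T$ is smooth along~$\ell$.

The normal bundle of~$C$ in the hyperplane is~$N|_C$. Near~$\ell$ it is an
extension of $\OO_C(3)$ by $\OO_T(C)|_C$. Thus
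$C\cdot\ell=L\cdot\ell-3\geq-3$.
\end{proof}

\begin{prop}
If $\sigma$ is sufficiently large, then no hyperplane section of~$X$ lies
on a cubic surface in its hyperplane.
\label{th:cubic}
\end{prop}
\begin{proof}
Suppose that there is a sequence of surfaces~$X$ with $\sigma\to\infty$,
each having a hyperplane section~$C$ on a cubic surface $\{f=0\}$. Then
$d\to\infty$ and $H\cdot L=o(d^2)$. In this proof implied constants are
absolute. We shall show that, for each fixed $j\geq0$ and all~$X$ far
enough in the sequence,
\begin{equation}
  \h^0\OO_C(j)=O\bigl((j+1)^2\bigr).
\label{eq:goal}
\end{equation}
This leads to a contradiction. Indeed, for fixed~$n$ and $\sigma>n$,
Lemma~\ref{th:sigma} gives
\[
  \binom{n+4}4\leq\h^0\OO_X(n)\leq\sum_{j=0}^n\h^0\OO_C(j)
  =O\bigl((n+1)^3\bigr),
\]
which fails for large~$n$.

\medskip\noindent
{\it Step 1: Reduction to an irreducible surface.}
We find a divisor $C_0\leq C$ lying on an irreducible quadric or cubic
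surface~$T$, with no component in the singular locus of~$T$, such that
\begin{equation}
  \deg C_0=d-o(d),\qquad p_a(C_0)/d\to\infty,\qquad
  \h^0\OO_C(j)\leq\h^0\OO_{C_0}(j)+O\bigl((j+1)^2\bigr).
\label{eq:reduction}
\end{equation}
By Lemma~\ref{th:plane}, plane curves on~$X$ have degree~$o(d)$. So $f$ is
not a product of linear forms.

Suppose that $f$ is the product of a linear form and an irreducible
quadric~$g$. Let $T=\{g=0\}$, and let $C_0$ be the greatest common divisor
of $C$ and $\Div(g|_X)$. Then $Y=C-C_0$ is a plane curve, of degree
$b=o(d)$. It has no component in common with $\Div(g|_X)-C_0$, so
$C_0\cdot Y\leq2b$ and $C_0^2\geq d-3b$. By~(\ref{eq:bmy}) and the Hodge
index theorem, $L\cdot C_0\geq d^{3/2}$ for large~$d$. So
$p_a(C_0)/d\to\infty$ by adjunction. The kernel of
$\OO_C(j)\to\OO_{C_0}(j)$ is $\OO_Y(Y+(j-1)H)$, and Lemma~\ref{th:plane}
completes the proof of~(\ref{eq:reduction}).

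Suppose next that $T=\{f=0\}$ is irreducible. If $T$ is normal, take
$C_0=C$; note that $\pi/d\to\infty$ by~(\ref{eq:bmy}). Otherwise the
singular locus of~$T$ is a double line~$\ell_0$. By Lemma~\ref{th:line} it
occurs in~$C$ with multiplicity $e\leq2$, and we put $C_0=C-e\ell_0$. If
$e>0$, then $2-d\leq\ell_0^2\leq-1$, the first inequality because
$H-\ell_0$ is nef. So $p_a(C_0)=\pi+O(d)$. The kernel of
$\OO_C(j)\to\OO_{C_0}(j)$ is filtered by the line bundles
$\OO_{\ell_0}((j-1)H+i\ell_0)$, $1\leq i\leq e$, which have degree less
than~$j$. Again~(\ref{eq:reduction}) holds.

\medskip\noindent
{\it Step 2: The class of $C_0$ on a resolution of~$T$.}
Let $\nu:T'\to T$ be the normalization and $\rho:\widehat T\to T'$ the
minimal resolution. By the classification of quadrics and cubics
(see~\cite[Chapters 8 and~9]{dolgachev}), $T$ is one of the following:
\begin{itemize}
\item[-] a smooth quadric or a quadric cone;
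\item[-] a cubic with at most rational double points;
\item[-] a cone over a smooth plane cubic;
\item[-] a projection of a cubic scroll $T'\subset\P^4$, smooth or a cone.
In this case $\nu_*\OO_{T'}/\OO_T\simeq\OO_{\ell_0}(-1)$.
\end{itemize}
In each case $-K_{T'}$ is ample. The irreducible curves of negative
self-intersection on~$\widehat T$ are bounded in number, and they have
bounded intersection numbers and genus at most one. Each of them is either
contracted by~$\rho$ or is a $(-1)$-curve which maps isomorphically onto a
line. The second kind does not occur for quadrics.

Let $C'$ be the Weil divisor on~$T'$ determined by~$C_0$, and let
$D=\rho^*C'$ be its pull-back in the sense of Mumford. Thus $D$ is an
effective $\Q$-divisor, orthogonal to the curves contracted by~$\rho$, and
$\rho_*\OO(-\lceil D\rceil)=\OO_{T'}(-C')$ (see~\cite{sakai}). For every
negative curve~$\Gamma$ we have
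\begin{equation}
  D\cdot\Gamma\geq-3.
\label{eq:almostnef}
\end{equation}
This is clear if $\Gamma$ is contracted by~$\rho$, or is a $(-1)$-curve of
multiplicity at most one in~$D$. In the remaining case it follows from
Lemma~\ref{th:line}.

Since $C_0$ has no embedded points, $\OO_{C_0}$ is a subsheaf of
$\nu_*\OO_{C'}$. The quotient is zero if $T$ is normal. Otherwise it is a
quotient of $\OO_{\ell_0}(-1)$ which is killed by the ideal of~$C_0$, so
its length is at most~$d$. The degrees of $\lceil D\rceil$ on the
contracted curves are bounded, so $R^1\rho_*\OO(-\lceil D\rceil)$ has
bounded length. Riemann--Roch on~$\widehat T$ now gives
\[
  p_a(C_0)\leq p_a(C')+d
  =\tfrac12\,(D^2+K_{T'}\cdot C')+d+O(1)\leq\tfrac12\,D^2+O(d).
\]
Hence $D^2/d\to\infty$ by~(\ref{eq:reduction}).

\medskip\noindent
{\it Step 3: Counting sections.}
Fix~$j$. Since $D\cdot H=d-o(d)$, both $(D-jH)^2$ and $(D-jH)\cdot H$ are
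eventually positive. So $D-jH$ is big. Let
\[
  D-jH=P+\sum a_i\Gamma_i
\]
be its Zariski decomposition. By~(\ref{eq:almostnef}),
$(\sum a_i\Gamma_i)\cdot\Gamma_k\geq-3-j$ for every~$k$. The inverse of the
negative definite matrix $(\Gamma_i\cdot\Gamma_k)$ has bounded,
non-positive entries. Hence $a_i=O(j+1)$. So
$E=\lceil D\rceil-jH-\lceil P\rceil$ is an effective divisor supported on
the~$\Gamma_i$, with coefficients $O(j+1)$.

As $P$ is nef and big, $\H^1\OO(-\lceil P\rceil)=0$ by the vanishing theorem
for $\Q$-divisors on surfaces~\cite{sakai}. From the sequence
\[
  0\to\OO(jH-\lceil D\rceil)\to\OO(-\lceil P\rceil)
   \to\OO_E(-\lceil P\rceil)\to0
\]
we get $\h^1\OO(jH-\lceil D\rceil)\leq\h^0\OO_E(-\lceil P\rceil)$. The last
sheaf has a filtration whose $O(j+1)$ factors are of the form
$\OO_{\Gamma_i}(jH-\lceil D\rceil+E')$ with $0\leq E'\leq E$.
By~(\ref{eq:almostnef}) their degrees are at most $O(j+1)$. Therefore
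\[
  \h^0\OO_{C_0}(j)\leq\h^0\OO_{C'}(j)
  \leq\h^0\OO_{T'}(j)+\h^1\OO_{\widehat T}(jH-\lceil D\rceil)
  =O\bigl((j+1)^2\bigr).
\]
Together with~(\ref{eq:reduction}) this proves~(\ref{eq:goal}).
\end{proof}

\begin{thm}
There is an integer~$d_0$ such that every smooth surface $X\subset\P^4$ of
degree at least~$d_0$ satisfies $\H^1\II_X(2)=0$. Consequently the smooth
surfaces in~$\P^4$ which are not quadratically normal belong to finitely
many components of the Hilbert scheme.
\label{th:main}
\end{thm}
\begin{proof}
Choose $\sigma_1\geq\sigma_0(2)$ such that Proposition~\ref{th:cubic} holds
for $\sigma\geq\sigma_1$. If $\sigma\leq\sigma_1$ and $d$ is large, then
$X$ is $2$-normal by Proposition~\ref{th:bounded}. Suppose that
$\sigma\geq\sigma_1$, and let $z\in\H^0\OO_X(2)$. By
Proposition~\ref{th:large} we have $qz=p$, with $\deg q\leq1$ and
$q|_X\neq0$. If $q$ did not divide~$p$, then $X\cap\{q=0\}$ would lie on a
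cubic surface, contrary to Proposition~\ref{th:cubic}. So $z$ is the
restriction of the quadric~$p/q$. The last assertion holds because smooth
surfaces of bounded degree in~$\P^4$ form a bounded family.
\end{proof}

\begin{rem}
We note two consequences.

\noindent
(i) If $d\geq d_0$, then every cubic surface through {\it any} hyperplane
section of~$X$ lifts to a cubic hypersurface through~$X$. The liaison
construction of~\cite{ar} starts from a cubic surface which does not lift,
so it has no counterpart in large degree.

\noindent
(ii) A smooth threefold $Y\subset\P^5$ is linearly normal~\cite{zak}. So
$\H^1\II_Y(2)$ injects into $\H^1\II_X(2)$, where $X$ is a general
hyperplane section. Hence the conjecture of Peskine and Van de Ven holds
for threefolds of degree at least~$d_0$.
\end{rem}

\begin{rem}
Is every smooth surface of large degree $t$-normal, for a given $t\geq3$?
The pull-back of the Veronese surface by a general map of~$\P^4$ given by
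forms of degree~$t$ is smooth of degree~$4t^2$ and is not $t$-normal. So a
bound would have to exceed~$4t^2$; in particular $d_0\geq17$. By
Theorem~\ref{th:rational}, a counterexample of large degree would meet some
hypersurface of degree $e<t$ in a curve lying on a complete intersection
surface of type $(e,e+t)$. We have excluded this only for $(e,t)=(1,2)$.
Our argument uses the classification of cubic surfaces, and in particular
the finiteness of their negative curves, which fails for surfaces of higher
degree.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ar}
H.~Abo and K.~Ranestad,
{\it Irregular elliptic surfaces of degree $12$ in the projective
fourspace}, arXiv:math/0210317.

\bibitem{acgh}
E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris,
{\it Geometry of algebraic curves~I}, Springer, 1985.

\bibitem{bc}
J.-B.~Bost and F.~Charles,
{\it Quasi-projective and formal-analytic arithmetic surfaces},
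arXiv:2206.14242.

\bibitem{dms}
P.~De Poi, E.~Mezzetti and J.~C.~Sierra,
{\it On the quadratic normality and the triple curve of three dimensional
subvarieties of~$\P^5$}, arXiv:0811.1515.

\bibitem{dolgachev}
I.~Dolgachev,
{\it Classical algebraic geometry}, Cambridge University Press, 2012.

\bibitem{ein}
L.~Ein,
{\it Vanishing theorems for varieties of low codimension},
in Algebraic geometry (Sundance, 1986), Lecture Notes in Math.~1311,
Springer, 1988.

\bibitem{efg}
Ph.~Ellia, D.~Franco and L.~Gruson,
{\it Smooth divisors of projective hypersurfaces}, arXiv:math/0507409.

\bibitem{ep}
G.~Ellingsrud and C.~Peskine,
{\it Sur les surfaces lisses de~$\P_4$},
Invent. Math. {\bf 95} (1989), 1--11.

\bibitem{hartshorne}
R.~Hartshorne,
{\it Cohomological dimension of algebraic varieties},
Ann. of Math. {\bf 88} (1968), 403--450.

\bibitem{laz}
R.~Lazarsfeld,
{\it Positivity in algebraic geometry I, II}, Springer, 2004.

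\bibitem{mr}
V.~B.~Mehta and A.~Ramanathan,
{\it Semistable sheaves on projective varieties and their restriction to
curves}, Math. Ann. {\bf 258} (1982), 213--224.

\bibitem{miyaoka}
Y.~Miyaoka,
{\it On the Chern numbers of surfaces of general type},
Invent. Math. {\bf 42} (1977), 225--237.

\bibitem{nori}
M.~V.~Nori,
{\it Zariski's conjecture and related problems},
Ann. Sci. \'Ecole Norm. Sup. {\bf 16} (1983), 305--344.

\bibitem{pls}
T.~Peternell, J.~Le Potier and M.~Schneider,
{\it Vanishing theorems, linear and quadratic normality},
Invent. Math. {\bf 87} (1987), 573--586.

\bibitem{ran}
Z.~Ran,
{\it Syst\`emes lin\'eaires complets de sections hypersurfaces sur les
vari\'et\'es projectives de codimension~$2$},
C. R. Acad. Sci. Paris {\bf 298} (1984).

\bibitem{roth}
L.~Roth,
{\it On the projective classification of surfaces},
Proc. London Math. Soc. {\bf 42} (1937), 142--170.

\bibitem{sakai}
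F.~Sakai,
{\it Weil divisors on normal surfaces},
Duke Math. J. {\bf 51} (1984), 877--887.

\bibitem{severi}
F.~Severi,
{\it Intorno ai punti doppi impropri di una superficie generale dello
spazio a quattro dimensioni, e a' suoi punti tripli apparenti},
Rend. Circ. Mat. Palermo {\bf 15} (1901), 33--51.

\bibitem{zak}
F.~L.~Zak,
{\it Tangents and secants of algebraic varieties},
Transl. Math. Monographs~127, Amer. Math. Soc., 1993.

\end{thebibliography}

\end{document}
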